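\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vP}{\vec{\Phi}}
\newcommand{\II}{\vec{\mathbb I}}
\newcommand{\WL}{{\mathcal W}_\Lambda}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Finiteness Theorems for Willmore Surfaces\\ and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

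{\bf Abstract :} {\it We prove that the closed Willmore surfaces of a given genus in $\R^m$ with energy below a given bound fall into finitely many deformation classes. In particular, their energies form a finite set. Nothing is assumed on the conformal class, on the Morse index, or on the size of the bound. We show in fact that these surfaces form a single family definable in the o-minimal structure $\R_{an,\exp}$. It follows that they realize finitely many knot types, that the energy identity of Bernard and Rivi\`ere holds without passing to the limit, and that their compactness theorem holds up to its threshold.}

\medskip

\noindent{\bf Math. Class.} 49Q10, 53A30, 58E20, 58D27, 03C64, 35J48.

\section{Introduction}

Let $\Sigma$ be a closed, connected, oriented surface of genus $g$, and let $m\ge3$. A smooth immersion $\vP$ of $\Sigma$ into $\R^m$ has an induced metric $g_{\vP}$, a second fundamental form $\II$, and a mean curvature vector $\vec H$, equal to half the trace of $\II$. Its {\it Willmore energy} is
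\[
W(\vP):=\int_\Sigma|\vec H|^2\ dvol_{g_{\vP}}\quad,
\]
and by the Gauss-Bonnet theorem
\begin{equation}\label{GB}
\int_\Sigma|\II|^2\ dvol_{g_{\vP}}=4\,W(\vP)-4\pi\chi(\Sigma)\quad.
\end{equation}
The energy is invariant under the diffeomorphisms of $\Sigma$ and the M\"obius transformations of $\R^m$. Its critical points are the {\it Willmore immersions}. The subject of this paper is the space
\[
\WL:=\big\{\vP:\Sigma\to\R^m\ \mbox{ smooth Willmore immersion}\ ;\ W(\vP)\le\Lambda\big\}\quad.
\]

For $\Sigma=S^2$, this space was described algebraically by Bryant \cite{Bry} when $m=3$ and by Montiel \cite{Mon} when $m=4$, and the energies are multiples of $4\pi$. In arbitrary genus there is no such description. The basic general result is the energy quantization of Bernard and Rivi\`ere.

\begin{Th}\label{th-BR}\cite{BR}
Let $\vP_k\in\WL$ be a sequence whose conformal classes stay in a compact part of the moduli space. Along a subsequence,
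\begin{equation}\label{identity}
\lim_{k\to\infty}W(\vP_k)=W(\vec\xi_\infty)+\sum_{s}W(\vec\eta_s)+\sum_t\big[W(\vec\zeta_t)-4\pi\theta_t\big]\quad,
\end{equation}
where $\vec\xi_\infty$ is a branched Willmore immersion of $\Sigma$, the $\vec\eta_s$ and $\vec\zeta_t$ are finitely many branched Willmore spheres, and the $\theta_t$ are integers.\hfill$\Box$
\end{Th}

This theorem tells how a sequence in $\WL$ can diverge. It does not tell how many Willmore surfaces there are. The quotient of $\WL$ by its invariance group is in general not compact: bubbles do form \cite{Marq}, and conformal classes do degenerate \cite{LS}. So $\WL$ might have infinitely many components, made of surfaces with thinner and thinner necks, whose energies accumulate at the right-hand side of (\ref{identity}). We prove that this never happens.

Let us say that two Willmore immersions are in the same {\it deformation class} if one is joined to a reparametrization of the other by a path of Willmore immersions, continuous in the $C^\infty$ topology. Our main result is the following.

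\begin{Th}\label{th-main}
For every $\Sigma$, every $m\ge3$ and every $\Lambda<+\infty$, the space $\WL$ consists of finitely many deformation classes, and $W$ takes only finitely many values on it. Likewise, the embeddings in $\WL$ form finitely many classes under deformation through Willmore embeddings.\hfill$\Box$
\end{Th}

Thus, in every genus and codimension, the critical values of the Willmore energy form a closed discrete subset of $\R$. Passing to the oriented double cover, one sees that this is also true for non-orientable surfaces.

Theorem~\ref{th-main} reflects a stronger property of $\WL$. A subset of a Euclidean space is called {\it definable} if it is obtained from polynomials, from the real exponential function, and from the restrictions of real-analytic functions to compact boxes, by means of finitely many equalities, inequalities, Boolean operations and projections. These sets make up the o-minimal structure $\R_{an,\exp}$ \cite{DM}. They have the same finiteness properties as semi-algebraic sets.

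\begin{Th}\label{th-def}
For every $\Sigma$, $m$ and $\Lambda$, there are definable sets $Y\subset\R^n$ and $S\subset Y\times\R^m$ such that the fibres of $S$ over $Y$ are exactly the surfaces $\vP(\Sigma)$ with $\vP\in\WL$.\hfill$\Box$
\end{Th}

For Willmore surfaces, bounds on the genus and the energy therefore play the role that a bound on the degree plays for algebraic surfaces.

\medskip

Near one smooth immersion, the accumulation of critical values is excluded by the \L ojasiewicz-Simon inequality of Chill, Fa\v sangov\'a and Sch\"atzle \cite{CFS}. This gives finiteness of the set of energies in the low energy ranges where strong compactness holds, such as those of \cite{BR}, \cite{LR} and \cite{Marq}. We know of no earlier result of this kind in positive genus for arbitrary $\Lambda$. The analysis of necks has been extended to degenerating conformal classes by Laurain and Rivi\`ere \cite{LR} under a condition on a residue, by Martino \cite{Mart} under a bound on the index, and by Li, Yin and Zhou \cite{LYZ} by means of three-circle inequalities (see also \cite{LQ}). These works identify the limit of the energies. For harmonic maps, \L ojasiewicz inequalities near a tree with one bubble were obtained by Rupflin \cite{Ru}.

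\medskip

No estimate with an error term can show that two close Willmore surfaces are joined by a path of Willmore surfaces. We look instead for an exact formula in the necks. We first show that the curvature decays exponentially along them. The only obstruction is the mode $x\log|x|$ identified in \cite{LYZ}. We remove it by considering at once all the sheets that cross a spherical shell: each contributes with the same sign to the first variation under a truncated dilation.

We then turn to the conformal Gauss map, which is harmonic. The central step of the paper, proposition~\ref{pr-neck}, states that on a neck of length $T$ this map is an {\it analytic} function of its boundary data and of finitely many further quantities, among which are $1/T$ and $T^je^{-T/M}$, up to and including $T=\infty$. The proof uses the loop of flat connections of a harmonic map \cite{Uh} and the holomorphic potentials of Dorfmeister, Pedit and Wu \cite{DPW}. A precedent is the theorem of Traizet \cite[Appendix B]{Tr} that the principal solution of a given potential through a neck of size $t$ is a smooth function of $t$ and $t\log t$. Here we need a formula that covers all solutions and is expressed in terms of their boundary values. Finally, we assemble the local formulas by a compactness argument in the manner of Cartan-Serre and Douady \cite{Dou}. The proof is not effective, and it gives no bound on the number of classes.

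\medskip

To state the applications, let $\beta^m_g$ be the infimum of $W$ in genus $g$, and let $\omega_g^m$ be the least value of $4\pi+\sum_i(\beta^m_{g_i}-4\pi)$ over the partitions $g=\sum_i g_i$ with $1\le g_i<g$ (so that $\omega^m_1=+\infty$). It is proved in \cite{BR} that for $m\in\{3,4\}$ and $\delta>0$, the Willmore immersions with $W<\min\{8\pi,\omega_g^m\}-\delta$ form a compact set in every $C^l$ topology, modulo M\"obius transformations and reparametrizations.

\begin{Th}\label{th-app}
\begin{itemize}
\item[(i)] In theorem~\ref{th-BR}, the energy $W(\vP_k)$ is equal to the right-hand side of (\ref{identity}) for all large $k$ in the subsequence.
\item[(ii)] The compactness theorem of \cite{BR} holds with $\delta=0$. In particular, the Willmore surfaces of genus $g$ in $\R^3$ with $W<8\pi$ form a compact set modulo the M\"obius group.
\item[(iii)] The embedded surfaces in $\WL$ belong to finitely many isotopy classes.
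\item[(iv)] For $\vP\in\WL$, the intersection of $\vP(\Sigma)$ with the zero set of a real polynomial of degree at most $d$ has at most $C(g,m,\Lambda,d)$ connected components.
\item[(v)] For fixed $m$, the energies below $8\pi$ of the closed oriented Willmore surfaces of all genera in $\R^m$ form an increasing sequence converging to $8\pi$.\hfill$\Box$
\end{itemize}
\end{Th}
By (v), the bound on the genus cannot be removed from theorem~\ref{th-main}.

\medskip

Section 2 collects the known results that we use. The decay estimate is proved in section 3. In section 4, we place a sequence of Willmore surfaces in a holomorphic family of curves. Section 5 contains the formula in the necks, and concerns only harmonic maps. The reduction to finite dimensions is carried out in section 6, and the theorems are proved in section 7.

\section{Preliminaries}

We fix $\Sigma$, $m$ and $\Lambda$, and we set $N:=m+2$. The letters $c$ and $C$ denote positive constants that do not depend on the index $k$ of a sequence, nor on the length $T$ of a neck. We write $u\simeq v$ when $c\,v\le u\le C\,v$.

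\subsection{Estimates for Willmore immersions}

Simon's monotonicity formula \cite{Si} gives, for every immersion of $\Sigma$, every $y\in\R^m$ and every $r>0$,
\begin{equation}\label{mono}
r^{-2}\,\mbox{Area}\big(\vP^{-1}(B_r(y))\big)+\int_\Sigma\frac{|(\vP-y)^\perp|^2}{|\vP-y|^4}\ dvol\le C\,W(\vP)\quad,
\end{equation}
where $\perp$ denotes the normal component. We use the $\ep$-regularity in the ambient form due to Kuwert and Sch\"atzle \cite[Theorems 2.10 and 3.5]{KS}: there is $\ep_0(m)>0$ such that, if $\vP$ is Willmore and the integral below is at most $\ep_0$, then for all $l\ge0$
\begin{equation}\label{epsreg}
r^{l+1}\,|\nabla^l\II|\le C_l\,\Big(\int_{\vP^{-1}(B_r(y))}|\II|^2\ dvol\Big)^{1/2}\qquad\mbox{on }\ \vP^{-1}(B_{r/2}(y))\quad.
\end{equation}
In a conformal chart, the Willmore equation is an analytic system of the form $\Delta^2\vP=f(\nabla\vP,\nabla^2\vP,\nabla^3\vP)$. Hence conformal Willmore immersions of class $C^4$ are real-analytic, and their convergence in $C^4$ to an immersion implies convergence in $C^\infty$.

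By \cite{CFS}, every Willmore immersion $\vP_0$ of $\Sigma$ has a $C^\infty$ neighborhood on which $|W(\vP)-W(\vP_0)|^{1-\alpha}\le C\,\|\nabla W(\vP)\|_{L^2}$, for some $\alpha\in(0,1/2]$. We only need the consequence that {\it $W$ is constant on each deformation class}.

\subsection{The conformal Gauss map}

We give $\R^N=\R\times\R^m\times\R$ the Lorentz product $\langle(a,x,b),(a',x',b')\rangle=x\cdot x'-ab'-a'b$. A point $x\in\R^m$ lifts to the null vector $\hat x:=(1,x,|x|^2/2)$. For an immersion $\vP$ with lift $\hat\Phi$, let $V$ be the span of $\hat\Phi$, $\p_1\hat\Phi$, $\p_2\hat\Phi$ and $\Delta_{g_{\vP}}\hat\Phi$. Its orthogonal complement consists of the vectors
\begin{equation}\label{nnu}
n_\nu:=(0,\nu,\vP\cdot\nu)+(\vec H\cdot\nu)\,\hat\Phi\quad,\qquad\nu\mbox{ normal to }\vP\quad.
\end{equation}
The {\it conformal Gauss map} $P$ of $\vP$ is the reflection equal to $1$ on $V$ and to $-1$ on $V^\perp$. By (\ref{nnu}), it is a smooth function of the position, the tangent plane and the mean curvature vector. A similarity of $\R^m$ acts on $P$ by conjugation with a Lorentz matrix. For the dilation by $e^t$ this matrix is $e^{tJ_0}$, where $J_0:=\mbox{diag}(-1,0,\ldots,0,1)$.

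A map $P$ from a Riemann surface into $GL_N(\C)$ is {\it harmonic} if $d*(P^{-1}dP)=0$. The conformal Gauss map of a Willmore immersion is harmonic (\cite{Bry} for $m=3$, \cite{Ej} in general).

\begin{Lm}\label{lm-rec}{\bf[Recovering the immersion]}
For $q\in\Sigma$, the set $\{x\in\R^m\,;\ P(q)\hat x=\hat x\,,\ dP(q)\hat x=0\}$ contains $\vP(q)$. If $q$ is not umbilic, it has at most two elements.\hfill$\Box$
\end{Lm}
{\bf Proof of lemma~\ref{lm-rec}.} A section $y$ of $V$ satisfies $(dP)y=(1-P)dy$. This vanishes for $y=\hat\Phi$. For $y=d\hat\Phi(v)$, its product with $n_\nu$ is $2\,\II^0(\cdot,v)\cdot\nu$, where $\II^0$ is the trace-free part of $\II$. If $q$ is not umbilic, one of the forms $\II^0\cdot\nu$ is non-zero, hence non-degenerate. The space $\{y\in V(q)\,;\ dP(q)y=0\}$ then meets the hyperplane of $V(q)$ spanned by $\hat\Phi,\p_1\hat\Phi,\p_2\hat\Phi$ only along $\R\hat\Phi$. So it has dimension at most two, and it contains at most two null lines.\hfill$\Box$

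\subsection{Families of stable curves}\label{s-curves}

We use the following form of the Deligne-Mumford compactness theorem \cite[Chapters X-XII]{ACG}. For each $n\ge3$, there are finitely many proper holomorphic families ${\mathcal C}\subset{\mathcal B}\times\C P^r$ of stable $n$-pointed curves $C_b$ of genus $g$ over polydiscs ${\mathcal B}$, such that any sequence of smooth $n$-pointed curves of genus $g$ has a subsequence isomorphic to fibres $C_{b_k}$ of one of them, with $b_k\to b_\infty\in{\mathcal B}$. We fix these families once and for all.

Near a smooth point of $C_{b_\infty}$, the space ${\mathcal C}$ has a chart of the form $(z,b)$. Convergence of maps defined on the $C_{b_k}$ is understood in these charts. Near a node, ${\mathcal C}$ is given by an equation $zw=\phi(b)$, where $\phi$ is holomorphic and $\phi(b_\infty)=0$. After multiplying $z$ and $w$ by a large constant, we call {\it neck} the part $\{|z|\le1,|w|\le1\}$ of a nearby smooth fibre. We identify it with $[0,T]\times S^1$ by
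\begin{equation}\label{neckcoord}
\phi(b)=e^{-T+i\vartheta}\quad,\qquad z=e^{-s-i\theta}\quad,\qquad w=e^{s-T+i(\theta+\vartheta)}\quad.
\end{equation}
Multiplying $z$ and $w$ by a further constant {\it shortens} the neck by a fixed length at both ends.

\subsection{Definable sets}

A map is definable if its graph is. Any set described by a first-order formula in definable sets is definable. This applies in particular to closures, to derivatives, and to the set of parameters for which a member of a definable family of maps is of class $C^4$ and solves a given algebraic differential equation. As $\R_{an,\exp}$ is o-minimal \cite{DM}, the following holds \cite[Chapters 3 and 6]{vdD}.
\begin{itemize}
\item[(O1)] A definable set has finitely many connected components, which are definable and path connected. The number of components of the fibres of a definable map is bounded.
\item[(O2)] Let $Z\subset\R^a\times\R^b\times\R^m$ be definable, with finite fibres over $\R^a\times\R^b$. Then its projection to $\R^a\times\R^b$ is a finite disjoint union of definable sets (cells), whose fibres over $\R^a$ are connected, and over each of which $Z$ is a finite disjoint union of graphs of continuous definable maps.
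\item[(O3)] Let $f$ be a definable map on a set $S\subset Y\times\R^b$, continuous on each fibre of $S$ over $Y$. Then $Y$ is a finite disjoint union of definable sets over each of which $f$ is continuous.
\end{itemize}

\section{Exponential decay in the neck regions of a closed Willmore immersion}

The deviation of $\vP$ from a union of planes through a point $y\in\R^m$ is measured by the scale-invariant function
\[
e_y:=|\vP-y|\,|\II|+\frac{|(\vP-y)^\perp|}{|\vP-y|}\quad.
\]

\begin{Lm}\label{lm-decay}{\bf[Decay in spherical shells]}
There are $\ep_1\in(0,1/2)$ and $c>0$ such that the following holds. Let $\vP\in\WL$, let $y\in\R^m$, and set $t:=\log|\vP-y|$. If $e_y\le\ep_1$ on the whole subset $\{t_1<t<t_2\}$ of $\Sigma$, then on this subset
\[
e_y\le\exp\big(-c\,\min\{t-t_1,t_2-t\}\big)\quad.
\]
\hfill$\Box$
\end{Lm}
{\bf Proof of lemma~\ref{lm-decay}.} Let $E(t)$ be the supremum of $e_y$ on the level set $\{\log|\vP-y|=t\}$, and zero if this set is empty. By iteration, it suffices to find $L$ and $\ep_1$ such that
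\[
\sup_{[t-L,t+L]}E\le\ep_1\qquad\Longrightarrow\qquad E(t)\le\frac12\sup_{[t-L,t+L]}E\quad.
\]
Suppose that there are none. After translations and dilations, we obtain $\vP_k\in\WL$ such that, with $y=0$, the numbers $\eta_k:=E_k(0)$ are positive and tend to zero, and $E_k\le2\eta_k$ on $[-k,k]$.

The function $|\vP_k|$ has no critical point in $\{|\log|\vP_k||<k\}$. This set is therefore a union of annuli, each of which crosses the whole shell. By (\ref{mono}) and (\ref{epsreg}), $\II_k$ and its derivatives are $O(\eta_k)$ over compact subsets of $\R^m\setminus\{0\}$. Along a subsequence, each annulus converges smoothly to a covering of a punctured plane through the origin. By (\ref{mono}), the degrees $d_i$ of these coverings are finite and the number of annuli is bounded. We may assume that this number is constant.

On the $i$-th annulus we pick a point with $|\vP_k|=1$, and we take the plane through the origin parallel to the tangent plane at this point. The height of the point over this plane is at most $2\eta_k$. The annulus is thus the graph of a function $\eta_ku^i_k$ over larger and larger domains of the $d_i$-fold cover of the punctured plane, and $u^i_k$ is locally bounded with all its derivatives. Up to rotations, a subsequence converges to a function $u^i$ with values in $\R^{m-2}$. Dividing the Willmore equation by $\eta_k$, we find $\Delta^2u^i=0$. Moreover
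\begin{equation}\label{limbound}
|x|\,|\nabla^2u^i|+\frac{|u^i-x\cdot\nabla u^i|}{|x|}\le2\quad,
\end{equation}
and for some $i$ the left-hand side takes the value $1$.

Write $x=e^{t+i\varphi}$, with $\varphi\in\R/2\pi d_i\Z$, and $u^i=e^tv^i$. Then $|\p_tv^i|\le2$ and
\[
\big((\p_t-1)^2+\p_\varphi^2\big)\big((\p_t+1)^2+\p_\varphi^2\big)v^i=0\quad.
\]
For the Fourier mode of frequency $\nu\in d_i^{-1}\Z$, the characteristic exponents are $\pm1\pm\nu$. They are real, and zero is one of them only if $|\nu|=1$, in which case it is double. Since $\p_tv^i$ is bounded on the whole line,
\[
v^i=\alpha^i(\varphi)+t\,\beta^i(\varphi)\quad,
\]
where $\alpha^i$ and $\beta^i$ are linear combinations of $\cos\varphi$ and $\sin\varphi$. If $\beta^i=0$, then $u^i$ is linear and the left-hand side of (\ref{limbound}) vanishes. Hence the $\beta^i$ are not all zero.

We now use that $\vP_k$ is critical on the closed surface $\Sigma$. Let $\chi$ be a smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, and let
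\[
\vP_{k,\sigma}:=\big(1+\sigma\,\chi(\log|\vP_k|)\big)\,\vP_k\quad.
\]
Outside the graphs over $\{|t|\le2\}$, this variation is locally a dilation and does not change the energy. Consider its effect on the graph of a function $\eta u$ over $\{|t|\le2\}$. The mean curvature of the deformed graph depends smoothly on $(\eta,\sigma,u)$ and vanishes for $\eta=0$. Hence $\eta^{-2}$ times its energy is smooth in $(\eta,\sigma,u)$ up to $\eta=0$. For $\eta=0$ and $u=u^i$, its value is $\frac14\int|\Delta u^i_\sigma|^2dx$, taken over $\{|h_\sigma(t)|\le2\}$, where
\[
u^i_\sigma:=e^t\big(\alpha^i+h_\sigma(t)\,\beta^i\big)
\]
and $h_\sigma$ is the inverse of $t\mapsto t+\log(1+\sigma\chi(t))$. We have $\Delta u^i_\sigma=e^{-t}(h_\sigma''+2h_\sigma')\beta^i$. As $h''_\sigma=O(\sigma)$, and $h_\sigma'=1$ at both ends of the interval,
\[
\frac14\int(h_\sigma''+2h'_\sigma)^2\,dt=\int(h'_\sigma)^2\,dt+O(\sigma^2)=\int_{-2}^2(1-\sigma\chi')\,dt+O(\sigma^2)=4+\sigma+O(\sigma^2)\quad.
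\]
Summing over the annuli, we obtain
\[
0=\lim_{k\to\infty}\ \eta_k^{-2}\,\frac{d}{d\sigma}\Big|_{\sigma=0}W(\vP_{k,\sigma})=\sum_i\int_0^{2\pi d_i}|\beta^i|^2\,d\varphi>0\quad,
\]
a contradiction.\hfill$\Box$

\section{The bubble-neck decomposition in a family of stable curves}

In this section, $\vP_k$ is an arbitrary sequence in $\WL$, with conformal Gauss maps $P_k$. We pass to subsequences freely. Bubbles and degenerations of the conformal class are treated together, by adding marked points. The outcome is the following.

\begin{Prop}\label{pr-dec}{\bf[Bubble-neck decomposition]}
Along a subsequence, the Riemann surfaces $(\Sigma,g_{\vP_k})$ can be identified with fibres $C_{b_k}$ of one of the families of section~\ref{s-curves}, with $b_k\to b_\infty$, in such a way that the following holds.
\begin{itemize}
\item[(a)] For each connected component $X$ of the smooth part of $C_{b_\infty}$, there are invertible matrices $G_k^X$ such that $P_k^X:=G^X_kP_k(G_k^X)^{-1}$ converges in $C^\infty_{loc}(X,GL_N)$.
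\item[(b)] For each node, there are a diagonal integer matrix $J$, an invertible matrix $P_*$ commuting with $J$, and invertible matrices $G_k$, such that on a suitably shortened neck $[0,T_k]\times S^1$
\begin{equation}\label{neckdecay}
\big|\nabla^l\big(e^{sJ}G_kP_kG_k^{-1}e^{-sJ}-P_*\big)\big|\le C\,\big(e^{-cs}+e^{-c(T_k-s)}\big)\qquad\mbox{for }\ 0\le l\le4\quad.
\end{equation}
Moreover, if $s_0$ stands for $0$ or $T_k$, and if $X$ contains the limit of the circle $\{s=s_0\}$, then $e^{s_0J}G_k(G^X_k)^{-1}$ converges in $GL_N$.\hfill$\Box$
\end{itemize}
\end{Prop}

Lemma~\ref{lm-decay} needs all the sheets in a shell to be almost flat. For this reason we first choose the scales in the ambient space.

\begin{Lm}\label{lm-scale}{\bf[Choice of the scales]}
Along a subsequence, there are smooth positive functions $\rho_k$ on $\R^m$ with $|\nabla^l\rho_k|\le C_l\,\rho_k^{1-l}$, and a fixed number $n\ge3$ of marked points on $\Sigma$, depending on $k$, with the following properties. Let $\hat g_k:=\rho_k(\vP_k)^{-2}g_{\vP_k}$, and let $\delta_k$ be the $\hat g_k$-distance to the set of marked points.
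\begin{itemize}
\item[(i)] $\rho_k(\vP_k)^{l+1}\,|\nabla^l\II_k|\le C_l$ for all $l\ge0$.
\item[(ii)] The marked points are at mutual $\hat g_k$-distances at least $c$, and each of them is within distance $1$ of two others.
\item[(iii)] For each connected component of $\{\delta_k>1\}$, there is $y\in\R^m$ such that $\rho_k(\vP_k)\simeq|\vP_k-y|$ and $e_y\le e^{-c\,\delta_k}$ on this component.\hfill$\Box$
\end{itemize}
\end{Lm}
{\bf Proof of lemma~\ref{lm-scale}.} {\it Step 1: the function $\rho_k$.} To a finite set $S\subset\R^m$ with at least two points we associate
\[
\rho(x):=\Big(\sum_{y\ne y'\in S}\big(|x-y|^2+|x-y'|^2\big)^{-1}\Big)^{-1/2}\quad.
\]
With constants depending only on the cardinality of $S$, this function is comparable to the distance from $x$ to the second nearest point of $S$, and $|\nabla^l\rho|\le C_l\,\rho^{1-l}$.

We start with a set $S_k$ of two points of $\vP_k(\Sigma)$, and its function $\rho_k$. Suppose that the maximum of $\rho_k(\vP_k)|\II_k|$ tends to infinity along a subsequence. Let it be attained at $q_k$, and set $y_k:=\vP_k(q_k)$ and $r_k:=|\II_k(q_k)|^{-1}$. Then $\rho_k(y_k)/r_k\to\infty$. As $\rho_k$ is uniformly Lipschitz, $|\II_k|\le2/r_k$ over $B_{2r_k}(y_k)$ for large $k$. By (\ref{epsreg}), the integral of $|\II_k|^2$ over $B_{r_k}(y_k)$ is at least $\min\{\ep_0,C_0^{-2}\}$. We add to $S_k$ the point $y_k$ and a point at distance $r_k$ from it, and we repeat.

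The balls $B_{r_k}(y_k)$ obtained at different stages are disjoint for large $k$. Indeed, suppose that a later ball $B_{r'_k}(y'_k)$ meets $B_{r_k}(y_k)$. The function $\rho'_k$ of the later stage satisfies $\rho'_k(y'_k)\le C(r_k+r'_k)$, so that $r_k'/r_k\to0$. Then $y'_k\in B_{2r_k}(y_k)$, and the value $1/r'_k$ contradicts the bound $|\II_k|\le2/r_k$. By (\ref{GB}), the process stops after finitely many stages. At that point $\rho_k(\vP_k)|\II_k|\le C$. Property (i) follows from (\ref{mono}) and (\ref{epsreg}), applied on balls of radius $c\,\rho_k$.

Around each of its points, the surface is therefore a graph over a disc of radius $c\,\rho_k$, with uniform bounds on all rescaled derivatives. In particular, the metrics $\hat g_k$ have uniformly bounded geometry: their curvatures are bounded with all derivatives, and their injectivity radii are bounded below.

\smallskip

{\it Step 2: the marked points.} For $y\in S_k$, let $r(y)$ be the distance from $y$ to the rest of $S_k$, and define the closed subsets of $\R$
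\begin{align*}
Z'_y&:=(-\infty,\log r(y)]\cup\{\log|y-y'|\ ;\ y'\in S_k\setminus\{y\}\}\quad,\\
Z_y&:=Z_y'\cup\{t\ ;\ e_y\ge\ep_1\mbox{ at some point where }\log|\vP_k-y|=t\}\quad.
\end{align*}
We observe that
\begin{equation}\label{far}
\dist(\log|x-y|,Z'_y)\ge1\qquad\Longrightarrow\qquad\dist(x,S_k)\ge\tfrac12|x-y|\quad\mbox{and}\quad\rho_k(x)\simeq|x-y|\quad.
\end{equation}
If $t\in Z_y$ and $\dist(t,Z'_y)\ge2$, it follows from (i) that $e_y\ge\ep_1/2$ on a $\hat g_k$-ball of radius $c$ centered on the level $t$. The integral of $e_y^2\,|\vP_k-y|^{-2}$ over the levels between $t-1$ and $t+1$ is then at least $c$. Its integral over $\Sigma$ is bounded, by (\ref{GB}) and (\ref{mono}). Hence $Z_y\cap[\log r(y),\infty)$ is covered by a bounded number of intervals of length one.

Let $\Theta_k$ be the set of points of $\Sigma$ whose image $x$ either lies in $S_k$ or satisfies, for some $y\in S_k$,
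\[
\dist(x,S_k)\ge\tfrac12|x-y|\qquad\mbox{and}\qquad\dist(\log|x-y|,Z_y)\le1\quad.
\]
It is not empty. Its image is covered by a bounded number of sets, each lying in a ball of some radius $R$ and on which $\rho_k\ge cR$. By (\ref{mono}) and Step 1, a maximal subset of $\Theta_k$ with mutual $\hat g_k$-distances at least $1$ has bounded cardinality. We mark its points, and next to each of them two more points at small fixed distances. This gives (ii), and $\delta_k\le1$ on $\Theta_k$.

\smallskip

{\it Step 3: proof of (iii).} Let $U$ be a component of $\{\delta_k>1\}$, let $q\in U$, and let $y$ be a point of $S_k$ nearest to $\vP_k(q)$. Set $t:=\log|\vP_k-y|$. As $q\notin\Theta_k$, we have $t_1+1<t(q)<t_2-1$ for some component $(t_1,t_2)$ of $\R\setminus Z_y$. This component is bounded, because $e_y\ge1$ at a maximum point of $t$. By (\ref{far}), the levels $t_1+1$ and $t_2-1$ lie in $\Theta_k$. So $U$ lies between these levels, where $\rho_k(\vP_k)\simeq|\vP_k-y|$. There $e_y<1/2$, and hence $|dt|_{\hat g_k}\simeq1$. Following the gradient of $t$ up to the nearer of the two levels, we get $\delta_k\le C\min\{t-t_1,t_2-t\}$ on $U$. Lemma~\ref{lm-decay} concludes.\hfill$\Box$

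\medskip

We now identify $\Sigma$, with the conformal structure of $\vP_k$ and the marked points, with a fibre $C_{b_k}$, where $b_k\to b_\infty$. We choose conformal metrics on the fibres near $C_{b_\infty}$ that are smooth on ${\mathcal C}$ away from the nodes and equal to $|dz/z|^2=|dw/w|^2$ near each node. Let $\gamma_k$ be the metric so obtained on $C_{b_k}$. These metrics have uniformly bounded geometry, and the marked points are uniformly separated for them.

\begin{Lm}\label{lm-comp}{\bf[Uniform control of the conformal factor]}
There holds $\hat g_k\simeq\gamma_k$ on $\Sigma$.\hfill$\Box$
\end{Lm}
{\bf Proof of lemma~\ref{lm-comp}.} Consider a pointed limit of $(\Sigma,\hat g_k,q_k)$. If $\delta_k(q_k)$ is bounded, it carries at least three marked points, by (ii). If $\delta_k(q_k)\to\infty$, it is a finite covering of a punctured plane, by (iii) and (\ref{mono}), hence a cylinder. A pointed limit of $(\Sigma,\gamma_k,q_k)$ is either a cylinder or a component of the smooth part of the stable curve $C_{b_\infty}$. So no pointed limit of either sequence is conformal to $\C$ with at most one marked point, or to $\C P^1$ with at most two.

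We conclude by the rescaling argument of Zalcman \cite{Za}. Suppose that the maximum $M_k$ of $\hat g_k/\gamma_k$ tends to infinity, and let it be attained at $q_k$. The identity from $(\Sigma,M_k\gamma_k,q_k)$ to $(\Sigma,\hat g_k,q_k)$ is holomorphic and $1$-Lipschitz, and its differential at $q_k$ is an isometry. In the limit we obtain a non-constant holomorphic map $f$ from $\C$ to a pointed limit $X$ of the $\hat g_k$. By Hurwitz's theorem, $f$ is injective. For the same reason its image contains at most one marked point, since the distances between marked points for $M_k\gamma_k$ tend to infinity. By uniformization, the existence of $f$ forces either $X=f(\C)$, or $X=\C P^1$ with one point omitted by $f$. Both cases have been excluded. The same argument bounds $\gamma_k/\hat g_k$.\hfill$\Box$

\medskip

\noindent{\bf Proof of proposition~\ref{pr-dec}.} For $q\in\Sigma$, consider the immersion
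\begin{equation}\label{resc}
\big(\vP_k-\vP_k(q)\big)\big/\rho_k(\vP_k(q))\quad.
\end{equation}
The function $\log\rho_k(\vP_k)$ is uniformly Lipschitz for $\hat g_k$. By lemma~\ref{lm-comp}, the metric induced by (\ref{resc}) is thus comparable to $\gamma_k$ on any $\gamma_k$-ball of fixed radius around $q$. By (i) and the equation $\Delta\vP=|\nabla\vP|^2\vec H$ of conformal immersions, all derivatives of (\ref{resc}) are uniformly bounded on such a ball. Taking points $q$ that converge to a point of $X$, we obtain (a), with $G_k^X$ the matrix of the similarity in (\ref{resc}).

Consider now a neck, and write $T$ for $T_k$. After shortening it, we have $\delta_k>1$ and $\delta_k\ge c\min\{s,T-s\}$ on it. By (iii) there is a point $y_k$ such that on the neck
\[
|\nabla\vP_k|\simeq|\vP_k-y_k|\qquad\mbox{and}\qquad e_{y_k}\le\mu_0(s):=\ep\,\big(e^{-cs}+e^{-c(T-s)}\big)\quad.
\]
By shortening further, we can make $\ep$ as small as we wish. The derivative of the oriented tangent plane is $O(\mu_0)$. Integrating from the middle of the neck, we see that this plane is within $C\mu_0(s)$ of a fixed plane. A rotation $O_k$ sends the latter to $\C=\R^2\times\{0\}$. Let $\psi$ be the projection of $O_k(\vP_k-y_k)$ to $\C$. The bound on $e_{y_k}$ and the conformality of $\vP_k$ give
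\[
|\psi|\simeq|\vP_k-y_k|\quad,\qquad|\nabla\psi|\le C\,|\psi|\quad,\qquad|(\p_s+i\p_\theta)\psi|\le C\mu_0\,|\psi|\quad.
\]
The winding number $d$ of $\psi$ on the circles is bounded, and we may assume that it does not depend on $k$. The function $\log(\psi\,e^{-d(s+i\theta)})$ is single-valued. Its oscillation on each circle is bounded, and the $s$-derivative of its mean over the circles is $O(\mu_0)$. Its oscillation on the whole neck is therefore bounded, which means that
\begin{equation}\label{size}
|\vP_k-y_k|\simeq R_k\,e^{ds}\qquad\mbox{for some }R_k>0\quad.
\end{equation}

Let $G_k$ be the matrix of the similarity $x\mapsto O_k(x-y_k)/R_k$, and let $J:=-d\,J_0$. Let $P_*$ be the conformal Gauss map of the plane $\C$, a constant diagonal matrix. On the circle $\{s=s_1\}$, the matrix $e^{sJ}G_kP_kG_k^{-1}e^{-sJ}$ is the conformal Gauss map of the immersion $e^{-ds_1}O_k(\vP_k-y_k)/R_k$. On this circle, the position of this immersion is bounded, while its height over $\C$, its tilt and its mean curvature are $O(\mu_0)$. Formula (\ref{nnu}) gives (\ref{neckdecay}) for $l=0$. All derivatives are uniformly bounded, by the first paragraph. Interpolation then gives (\ref{neckdecay}) for $l\le4$, with a smaller $c$.

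Finally, by (\ref{size}), the similarities with matrices $e^{s_0J}G_k$ and $G_k^X$ differ by a similarity that stays in a compact set. It converges along a subsequence.\hfill$\Box$

\section{An analytic formula for harmonic maps in neck regions}

We fix a diagonal integer $N\times N$ matrix $J$ and an even integer $M\ge4$. Let $q$ be the largest eigenvalue of $\ad J=[J,\cdot\,]$. For $T\ge2$ and $0\le s\le T$, we set
\[
\tau:=e^{-T/M}\quad,\qquad\mu(s):=e^{-2s/M}+e^{-2(T-s)/M}=2\tau\cosh\frac{2s-T}{M}\quad,
\]
and we introduce two finite lists of elementary functions,
\[
\bt(T):=\Big(\frac1T\,,\ (\tau\,T^j)_{0\le j\le2q+1}\Big)\quad,\qquad
\be(s,T):=\Big(\frac sT\,,\ (s^je^{-s})_{0\le j\le q}\,,\ ((T-s)^je^{s-T})_{0\le j\le q}\Big)\quad.
\]
Note that $\tau$ is a coordinate of $\bt(T)$, and that $\bt(T)\to0$ as $T\to\infty$. Let ${\mathcal E}$ be the closure of the set of all values of $\be(s,T)$ with $T\ge2$ and $1\le s\le T-1$. It is compact.

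A smooth map $Q:[0,T]\times S^1\to GL_N(\C)$ is called an {\it $\ep$-neck map} if $e^{-sJ}Qe^{sJ}$ is harmonic and
\[
|\nabla^l(Q-1)|\le\ep\,\mu\qquad\mbox{for }\ 0\le l\le4\quad.
\]
Its {\it boundary data} $\bd(Q)$ are the restrictions of $Q-1$ and $\p_sQ$ to the two boundary circles. They belong to the separable Banach space ${\mathcal D}:=C^3(S^1,\C^{N\times N})^4$.

\begin{Prop}\label{pr-neck}{\bf[Neck formula]}
There exist $\ep>0$, $T_0>2$, a finite-dimensional space ${\mathcal V}$, an open ball $\Omega$ centered at the origin of ${\mathcal D}\times{\mathcal V}\times\C^{2q+3}$, a complex neighborhood $\Omega'$ of ${\mathcal E}\times S^1$, and a holomorphic map ${\mathbf Q}:\Omega\times\Omega'\to\C^{N\times N}$, all depending only on $J$ and $M$, with the following property. For every $T\ge T_0$ and every $\ep$-neck map $Q$ on $[0,T]\times S^1$, there is $\kappa\in{\mathcal V}$ such that $(\bd(Q),\kappa,\bt(T))\in\frac12\Omega$ and
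\begin{equation}\label{formula}
Q(s,\theta)={\mathbf Q}\big(\bd(Q),\kappa,\bt(T)\,;\,\be(s,T),\theta\big)\qquad\mbox{for }\ 1\le s\le T-1\quad.
\end{equation}
\hfill$\Box$
\end{Prop}

For the proof, we attach to $Q$ a loop-valued map $\Psi$ which is a product of three explicit factors. We then show that the parameters of these factors depend analytically on the boundary data.

\subsection{Function spaces}

We introduce a spectral parameter $\lambda$, with $|\lambda|=1$, and we expand matrix-valued functions in the basis $E_{ab}\,e^{in\theta}\lambda^j$, where the $E_{ab}$ are the elementary matrices. For $r\in\{0,1\}$, let $\cA^r$ and $\cX^r$ be the spaces defined by the norms
\[
\|u\|_{\cA^r}:=\sum(1+|n|)^r\,|u_{abnj}|\qquad\mbox{and}\qquad\|u\|_{\cX^r}:=\sum(1+|n|)^r\sup_{0\le s\le T}\frac{|u_{abnj}(s)|}{\mu(s)}\quad.
\]
The coefficients are constants for $\cA^r$, and continuous functions of $s$ for $\cX^r$. In all four spaces, $\|uv\|\le2\|u\|\,\|v\|$. The mean of $u$ with respect to $\theta$ is denoted by $\langle u\rangle$.

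Each of these algebras is the direct sum of two closed subalgebras. The {\it positive} one consists of the series in non-negative powers of $\lambda$. The {\it negative} one consists of the series in non-positive powers of $\lambda$ that vanish at $\lambda=1$. By the inverse function theorem, every $\Psi$ close to $1$ has a unique {\it Birkhoff factorization}
\begin{equation}\label{Birk}
\Psi=F_+F_-^{-1}\quad,
\end{equation}
with $F_+-1$ small and positive, and $F_--1$ small and negative. The factors depend holomorphically on $\Psi$. By uniqueness, the factorization commutes with evaluation at a given $s$ or $\theta$.

The three operators $L_0:=\ad J$ and $L_\pm:=\ad J\mp i\p_\theta$ are diagonal in our basis, with integer eigenvalues. They define commuting derivations
\[
D_0:=\p_s-L_0\quad,\qquad D_\pm:=\p_s-L_\pm=D_0\pm i\p_\theta\quad.
\]
Let $*$ be one of the symbols $0,+,-$, and write $u_\nu$ for the component of $u$ on which $L_*=\nu$. Let $s_\nu$ be $0$, $T/2$ or $T$, according as $\nu<0$, $\nu=0$ or $\nu>0$. We define a trace, an extension and a Green operator by
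\begin{align*}
\tr_*u&:=\sum_{\nu<0}u_\nu(0)+\tau^{-1}u_0(T/2)+\sum_{\nu>0}u_\nu(T)\quad,\\
(\ext_*x)(s)&:=\sum_{\nu<0}e^{\nu s}x_\nu+\tau\,x_0+\sum_{\nu>0}e^{\nu(s-T)}x_\nu\quad,\\
(\cG_*f)(s)&:=\sum_\nu\int_{s_\nu}^se^{\nu(s-s')}f_\nu(s')\,ds'\quad.
\end{align*}
There holds
\[
\Big|\int_{s_\nu}^se^{\nu(s-s')}\mu(s')\,ds'\Big|\le\frac{C\,\mu(s)}{1+|\nu|}\quad.
\]
For $\nu\ne0$ this follows from $\mu(s')\le e^{|s-s'|/2}\mu(s)$, and for $\nu=0$ from $|\sinh|\le\cosh$. Consequently the operators
\begin{equation}\label{bounded}
\tr_*:\cX^r\to\cA^r\quad,\quad\ext_*:\cA^r\to\cX^r\quad,\quad\cG_*:\cX^r\to\cX^r\quad,\quad\cG_\pm:\cX^0\to\cX^1
\end{equation}
are bounded uniformly in $T$. The unique solution of $D_*u=f$, $\tr_*u=x$ is
\begin{equation}\label{duhamel}
u=\ext_*x+\cG_*f\quad.
\end{equation}

\subsection{Factorization of neck maps}

To a small pair $x=(x_+,x_-)\in\cA^1\times\cA^1$ we associate
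\[
K_+:=1+\ext_+(x_+-\langle x_+\rangle)\quad,\qquad A:=\ext_+\langle x_+\rangle\quad,\qquad K_-:=1+\ext_-x_-\quad.
\]
We let $\Gamma$ be the solution of $\Gamma=1+\cG_0(A\Gamma)$. It exists and is unique by contraction. It does not depend on $\theta$, and $\|\Gamma-1\|_{\cX^1}\le C\|x\|$. We set
\[
\Psi_x:=K_+\,\Gamma\,K_-\quad.
\]
Since $D_\pm K_\pm=0$ and $D_\pm\Gamma=A\Gamma$, we have
\begin{equation}\label{DPsi}
D_-\Psi_x=(K_+A-2i\,\p_\theta K_+)\,\Gamma K_-\quad,\qquad D_+\Psi_x=K_+A\Gamma K_-+2i\,K_+\Gamma\,\p_\theta K_-\quad.
\end{equation}
With $F_\pm$ the Birkhoff factors of $\Psi_x$, we define
\[
{\mathcal F}_T(x):=\Big(\tr_\pm(F_\pm-1)\ ,\ \tr_\mp\big(F_\pm^{-1}D_\pm F_\pm\big)\Big)\ \in\ (\cA^1)^2\times(\cA^0)^2\quad.
\]

\begin{Lm}\label{lm-fact}{\bf[Parameters of a neck map]}
Let $Q$ be an $\ep$-neck map, with $\ep$ small independently of $T$, and let $U_\pm:=\frac12Q^{-1}D_\pm Q$. There is $x$ with $\|x\|\le C\ep$ such that the Birkhoff factors of $\Psi_x$ satisfy
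\begin{equation}\label{Fpm}
D_\pm F_\pm=(1-\lambda^{\pm1})\,F_\pm U_\pm\quad,\qquad\tr_\pm(F_\pm-1)=0\quad.
\end{equation}
In particular, ${\mathcal F}_T(x)=\big(0\,,\,(1-\lambda^{\pm1})\tr_\mp U_\pm\big)$.\hfill$\Box$
\end{Lm}
{\bf Proof of lemma~\ref{lm-fact}.} Two $\theta$-derivatives control the sum of the Fourier coefficients, so $\|U_\pm\|_{\cX^0}\le C\ep$. The Maurer-Cartan identity and the harmonicity of $e^{-sJ}Qe^{sJ}$ read
\[
D_-U_+-D_+U_-+2[U_-,U_+]=0\quad,\qquad D_-U_++D_+U_-=0\quad.
\]
Together they say that the two operators $D_\pm+(1-\lambda^{\pm1})U_\pm$ commute for every $\lambda$.

By (\ref{bounded}), the equations $F_\pm=1+\cG_\pm\big((1-\lambda^{\pm1})F_\pm U_\pm\big)$ are solved by iteration, with $\|F_\pm-1\|_{\cX^1}\le C\ep$. The solutions satisfy (\ref{Fpm}), and they are smooth inside the cylinder by ellipticity. The iteration shows that $F_+-1$ is positive and $F_--1$ is negative. So $F_\pm$ are the Birkhoff factors of $\Psi:=F_+F_-^{-1}$. It remains to write $\Psi$ in the form $\Psi_x$.

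Consider the potential
\[
\xi:=(D_-\Psi)\Psi^{-1}=(D_-F_+)F_+^{-1}-(1-\lambda^{-1})F_+U_-F_+^{-1}\quad.
\]
As $D_-=D_+-2i\p_\theta$, we have $\|\xi\|_{\cX^0}\le C\ep$. Conjugation by $F_+$ turns the two commuting operators into $D_+$ and $D_--\xi$. Hence $D_+\xi=0$.

We bring $\xi$ to Floquet normal form by solving
\[
K_+=1+(-2i\p_\theta)^{-1}\big(\xi K_+-K_+\langle\xi K_+\rangle\big)\quad,
\]
where $(-2i\p_\theta)^{-1}$ acts on functions of mean zero. We look for $K_+-1$ in the closed subspace of $\cX^1$ formed by the elements of mean zero annihilated by $D_+$. The right-hand side preserves these conditions, and it is a contraction on a ball of radius $C\ep$. Let $K_+$ be the fixed point and $A:=\langle\xi K_+\rangle$. Then $D_+K_+=D_+A=0$ and
\[
D_-K_+=-2i\,\p_\theta K_+=\xi K_+-K_+A\quad.
\]
With $\Gamma=1+\cG_0(A\Gamma)$, we get $D_-(K_+\Gamma)=\xi K_+\Gamma$. Therefore $K_-:=(K_+\Gamma)^{-1}\Psi$ satisfies $D_-K_-=0$. By (\ref{duhamel}), $\Psi=\Psi_x$ for $x_+:=\tr_+(K_+-1+A)$ and $x_-:=\tr_-(K_--1)$.\hfill$\Box$

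\subsection{Dependence on the length of the neck}

We say that a quantity depending on $x$ and $T$ is {\it holomorphic in $(x,\bt)$} if, for $x$ small and $T$ large, it is the value at $(x,\bt(T))$ of a holomorphic map defined near the origin. The factors $K_\pm$ are power series in $e^{-s}$, $e^{s-T}$ and $\tau$. Powers of $s$ and $T$ come only from $\Gamma$.

\begin{Lm}\label{lm-Gamma}{\bf[The resonant factor]}
There is a holomorphic map ${\mathbf\Gamma}(x,\bt,\be)$ with values in the $\theta$-independent elements of $\cA^1$, defined for $(x,\bt)$ near the origin and for all $\be$ whose first coordinate has modulus less than $2$, such that ${\mathbf\Gamma}(0,\bt,\be)=1$ and, for $x$ small and $T$ large,
\[
\Gamma(s)={\mathbf\Gamma}\big(x,\bt(T),\be(s,T)\big)\qquad\mbox{for }\ 0\le s\le T\quad.
\]
Moreover $\Gamma(0)$, $\Gamma(T)$ and $\tau^{-1}(\Gamma(T/2)-1)$ are holomorphic in $(x,\bt)$.\hfill$\Box$
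\end{Lm}
{\bf Proof of lemma~\ref{lm-Gamma}.} We decompose with respect to $L_0$, whose eigenvalues lie in $[-q,q]$. Let $a:=\langle x_+\rangle$, let $\nu^+:=\max\{\nu,0\}$, and write
\[
\Gamma(s)=\sum_\nu e^{\nu s-\nu^+T}\,w_\nu(s)\quad.
\]
The equation $D_0\Gamma=A\Gamma$ becomes a system with constant coefficients for $w=\sum w_\nu$. The term $a_\omega w_\nu$ enters $\p_sw_{\omega+\nu}$ with the coefficient $\tau$ if $\omega=0$, and with the coefficient
\[
\exp\big(-(\omega^++\nu^+-(\omega+\nu)^+)\,T\big)\qquad\mbox{if }\ \omega\ne0\quad.
\]
The latter is $1$ when $\omega\nu\ge0$, and a positive integer power of $\tau$ otherwise. The problem defining $\Gamma$ therefore takes the form
\[
w=1+I({\mathcal N}+\tau{\mathcal M})\,w\quad.
\]
Here $I$ integrates the component $w_\nu$ from $s_\nu$. The operators ${\mathcal N}$ and ${\mathcal M}$ are linear in $a$, the first is independent of $T$, and the second is polynomial in $\tau$. Moreover, ${\mathcal N}$ strictly increases $|\nu|$, and it preserves the sign of $\nu$ when $\nu\ne0$. Hence $(I{\mathcal N})^{q+1}=0$. With $R:=\sum_{j\le q}(I{\mathcal N})^j$, the equation is equivalent to
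\begin{equation}\label{w}
(1-\tau RI{\mathcal M})\,(w-R1)=\tau RI{\mathcal M}R1\quad.
\end{equation}

The component of $R1$ with $\nu=0$ is $1$. Those with $\nu<0$ involve only integrations from $0$. They are polynomials in $s$ of degree at most $q$, whose coefficients are polynomials in $a$ that do not depend on $T$. Those with $\nu>0$ are such polynomials in $T-s$. The contribution of $R1$ to $\Gamma$ is thus a polynomial in $a$ and $\be(s,T)$.

To treat $w-R1$, we work in the Banach space of power series $\sum c_j\sigma^j$ in $\sigma:=s/T$, with the norm $\sum2^j\|c_j\|_{\cA^1}$. On this space, $I$ is $T$ times a bounded operator that does not depend on $T$. So $\tau RI{\mathcal M}$ and $\tau RI{\mathcal M}R1$ are polynomials in $a$ and in the $\tau T^j$ with $j\le2q+1$, and they vanish for $a=0$. By (\ref{w}), $w-R1$ is holomorphic in $(x,\bt)$ with values in this space. This defines ${\mathbf\Gamma}$.

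The vectors $\be(0,T)$ and $\be(T,T)$ are polynomials in $\bt(T)$, which proves the assertion on $\Gamma(0)$ and $\Gamma(T)$. At $s=T/2$, the component of $\Gamma-1$ with $\nu=0$ vanishes. The other components of $\tau^{-1}(\Gamma-1)$ are $\tau^{M|\nu|/2-1}w_\nu(T/2)$. The exponent is a positive integer, and one factor $\tau$ absorbs the powers of $T$ coming from $R1$.\hfill$\Box$

\begin{Lm}\label{lm-inv}{\bf[Inversion up to infinite length]}
There is a holomorphic map ${\mathbf x}$, defined near the origin and vanishing there, such that $x={\mathbf x}({\mathcal F}_T(x),\bt(T))$ for all $x$ in a fixed ball around $0$ and all large $T$.\hfill$\Box$
\end{Lm}
{\bf Proof of lemma~\ref{lm-inv}.} {\it Step 1: ${\mathcal F}_T(x)$ is holomorphic in $(x,\bt)$.} Let
\[
\zeta(s):=(K_+-1,\,K_--1,\,A,\,\Gamma-1)(s)\in(\cA^1)^4\quad.
\]
For $D=D_\pm$, differentiating (\ref{Birk}) gives
\[
F_+^{-1}(D\Psi_x)F_-=F_+^{-1}DF_+-F_-^{-1}DF_-\quad,
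\]
and the right-hand side is the splitting of the left-hand side into its positive and negative parts. In view of (\ref{DPsi}), the values at $s$ of $F_\pm-1\in\cA^1$ and of $F_\pm^{-1}D_\pm F_\pm\in\cA^0$ are therefore given by $f(\zeta(s))$, where $f$ is a fixed holomorphic map with $f(0)=0$. By the definition of $\ext_\pm$ and by lemma~\ref{lm-Gamma}, the quantities $\zeta(0)$, $\zeta(T)$ and $\tau^{-1}\zeta(T/2)$ are holomorphic in $(x,\bt)$. Since $\tau^{-1}f(\tau\zeta)$ extends holomorphically to $\tau=0$, we conclude that ${\mathcal F}_T(x)={\mathbf F}(x,\bt(T))$, with ${\mathbf F}$ holomorphic near the origin and ${\mathbf F}(0,0)=0$.

\smallskip

{\it Step 2: the differential $d{\mathcal F}_T(0)$ has a left inverse bounded uniformly in $T$.} Let a dot denote the derivative at $0$ in the direction $x$. Then
\begin{align}
\dot\Psi&=\ext_+(x_+-\langle x_+\rangle)+\cG_0\ext_+\langle x_+\rangle+\ext_-x_-\quad,\label{lin1}\\
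D_-\dot\Psi&=\ext_+\big(\langle x_+\rangle-2i\,\p_\theta x_+\big)\quad.\label{lin2}
\end{align}
In particular $D_+D_-\dot\Psi=0$. The splitting $\dot\Psi=\dot F_+-\dot F_-$ commutes with $D_\pm$, so $D_+D_-\dot F_\pm=0$ as well. Write $d{\mathcal F}_T(0)x=(y_\pm,y'_\pm)$, that is, $y_\pm=\tr_\pm\dot F_\pm$ and $y'_\pm=\tr_\mp D_\pm\dot F_\pm$. Two applications of (\ref{duhamel}) give
\[
D_\pm\dot F_\pm=\ext_\mp y'_\pm\quad,\qquad\dot F_\pm=\ext_\pm y_\pm+\cG_\pm\ext_\mp y'_\pm\quad.
\]
By (\ref{bounded}), both $\dot\Psi\in\cX^1$ and
\[
D_-\dot\Psi=D_+\dot F_+-2i\,\p_\theta\dot F_+-D_-\dot F_-\in\cX^0
\]
are obtained from $(y_\pm,y'_\pm)$ by uniformly bounded linear operators defined on the whole target space. The operator $\langle\cdot\rangle-2i\p_\theta$ is an isomorphism from $\cA^1$ to $\cA^0$. Applying $\tr_+$ to (\ref{lin2}), we thus recover $x_+$. Applying $\tr_-$ to (\ref{lin1}), we then recover $x_-$. This defines the required left inverse $S_T$.

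\smallskip

{\it Step 3.} By Step 1, $d{\mathcal F}_T(0)$ converges in norm to $\p_x{\mathbf F}(0,0)$. By Step 2, $S_T\,\p_x{\mathbf F}(0,0)$ is then close to the identity for large $T$. Hence $\p_x{\mathbf F}(0,0)$ has a bounded left inverse $S$. The map $(x,\bt)\mapsto(S{\mathbf F}(x,\bt),\bt)$ is biholomorphic near the origin. We let ${\mathbf x}(y,\bt)$ be the first component of its inverse at $(Sy,\bt)$.\hfill$\Box$

\medskip

\noindent{\bf Proof of proposition~\ref{pr-neck}.} Let $Q$ be an $\ep$-neck map, and let $x$ and $F_\pm$ be given by lemma~\ref{lm-fact}. We set
\[
h:=F_+|_{\lambda=-1}\ Q^{-1}\quad.
\]
By (\ref{Fpm}), $D_+h=0$. Hence $h=1+\ext_+x'$, where $x':=\tr_+(h-1)$ has norm at most $C\ep$ in $\cA^0$. Let $\kappa$ be the collection of the components with $\nu=0$ of the three traces $\tr_-U_+$, $\tr_+U_-$ and $x'$. They do not depend on $\lambda$ and involve only frequencies $|n|\le q$. So $\kappa$ lies in a fixed finite-dimensional space ${\mathcal V}$, and $|\kappa|\le C\ep$.

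The other components of $\tr_\mp U_\pm$ are read on the boundary circles, and they are holomorphic functions of $\bd(Q)$. By lemmas~\ref{lm-fact} and~\ref{lm-inv}, $x$ is therefore a holomorphic function of $(\bd(Q),\kappa,\bt(T))$, vanishing at the origin. The same is true of $F_+-1$ on the boundary circles, by Step 1 above, and hence of $x'$.

It remains to compute $Q=h^{-1}F_+|_{\lambda=-1}$ at a point $(s,\theta)$ with $1\le s\le T-1$. For $u\in\cA^0$, the component $u_\nu$ with respect to $L_\pm$ is a trigonometric polynomial in $\theta$ of degree at most $|\nu|+q$. The series
\[
\sum_{\nu<0}z_1^{|\nu|}\,u_\nu(\theta)+\tau\,u_0(\theta)+\sum_{\nu>0}z_2^{\nu}\,u_\nu(\theta)
\]
is thus holomorphic in all its arguments for $|z_1|,|z_2|<1/2$ and $|\mbox{Im}\,\theta|<1/2$, with values in the algebra of absolutely convergent series in $\lambda$. For $z_1=e^{-s}$ and $z_2=e^{s-T}$, which are coordinates of $\be(s,T)$ bounded by $1/e$, its sum is $(\ext_\pm u)(s,\theta)$. Together with lemma~\ref{lm-Gamma}, this expresses $h(s,\theta)$ and $\Psi_x(s,\theta)$ as holomorphic functions of $(x,x',\bt,\be,\theta)$. They equal $1$ when $x$ and $x'$ vanish. As ${\mathcal E}\times S^1$ is compact, they stay close to $1$ on a neighborhood $\Omega'$ of this set when $(\bd,\kappa,\bt)$ lies in a small ball $\Omega$. There we may invert $h$ and take the Birkhoff factor $F_+$, which defines ${\mathbf Q}$. We finally choose $\ep$ so small and $T_0$ so large that $(\bd(Q),\kappa,\bt(T))\in\frac12\Omega$.\hfill$\Box$

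\section{Reduction to a finite-dimensional family}

Let ${\mathcal C}\to{\mathcal B}$ be one of the families of section~\ref{s-curves}. We view $\C P^r$ as a real algebraic subset of a Euclidean space. The part of ${\mathcal C}$ over a compact polydisc ${\mathcal B}'\subset{\mathcal B}$ is then compact and semi-analytic, hence definable. By a {\it definable family of maps} we mean a definable set $Y$, a definable map $b:Y\to{\mathcal B}'$ such that all the fibres $C_{b(y)}$ are smooth, and a definable map $f$ on $\{(y,q)\,;\ y\in Y,\ q\in C_{b(y)}\}$. The family {\it contains} a map on a Riemann surface if this map is one of the $f(y,\cdot)$, up to a biholomorphism.

\begin{Prop}\label{pr-fam}{\bf[Definability of the conformal Gauss maps]}
The conformal Gauss maps of all the elements of $\WL$ are contained in finitely many definable families.\hfill$\Box$
\end{Prop}
{\bf Proof of proposition~\ref{pr-fam}.} In the first three steps, we consider a sequence as in proposition~\ref{pr-dec}, and we construct one definable family that contains a subsequence of the $P_k$.

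\smallskip

{\it Step 1: covering by cylinders.} The {\it core} of a cylinder $[0,T]\times S^1$ is the set $\{1<s<T-1\}$. At a node, we choose $M$ such that $2/M$ is less than the exponent $c$ in (\ref{neckdecay}). After shortening the neck,
\[
Q_k:=P_*^{-1}e^{sJ}G_kP_kG_k^{-1}e^{-sJ}
\]
is an $\ep$-neck map, with $\ep$ as in proposition~\ref{pr-neck}. In the limit fibre, the core of this neck becomes the union of the two {\it halves} $\{0<|z|<1/e\}$ and $\{0<|w|<1/e\}$.

The rest of $C_{b_\infty}$, apart from the nodes, is a compact subset of its smooth part. We treat it with the same proposition, taking $J=0$, $M=4$ and $T=T_0$. In a chart $(z,b)$, each of its points lies in the core of an annulus $\{re^{-T_0}\le|z-z_0|\le r\}$ with $r$ arbitrarily small. By (a), the map $Q_k:=P^X_k(z_0)^{-1}P_k^X$ is an $\ep$-neck map on this annulus if $r$ is small and $k$ is large.

We obtain in this way finitely many cylinders, indexed by $\alpha$, whose cores cover every smooth fibre near $C_{b_\infty}$. Each carries a neck map
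\begin{equation}\label{QP}
Q_k^\alpha=e^{sJ_\alpha}\,G^\alpha_k\,P_k\,\tilde G^\alpha_k\,e^{-sJ_\alpha}\quad,
\end{equation}
with constant invertible matrices $G_k^\alpha$ and $\tilde G^\alpha_k$, and (\ref{formula}) holds on its core. If $s_0$ is an end of the cylinder, lying over the component $X$, then
\begin{equation}\label{trans}
Q^\alpha_k=e^{(s-s_0)J_\alpha}\ B_k\,P_k^X\,\tilde B_k\ e^{-(s-s_0)J_\alpha}\quad,
\end{equation}
where the {\it transition matrices} $B_k$ and $\tilde B_k$ converge in $GL_N$, by proposition~\ref{pr-dec}.

\smallskip

{\it Step 2: a fixed point equation.} Let $\bd_k$ be the collection of the boundary data of all the $Q^\alpha_k$. Let $p_k$ be the finite-dimensional vector formed by $b_k$, by the angles $\vartheta$ and the lists $\bt(T)$ of the nodes, and by the vectors $\kappa$ and the transition matrices of all the cylinders. Along a subsequence, $p_k\to p_\infty$. By (a) and (\ref{trans}), $\bd_k$ converges to some $\bd_\infty$. For each $\alpha$, the limit of $(\bd,\kappa,\bt)$ lies in the corresponding ball $\Omega$, because the sequence lies in $\frac12\Omega$.

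By (\ref{neckcoord}), each boundary circle of each cylinder is parametrized by $\theta$, analytically in $(\theta,b,\vartheta)$. In the limit it lies in the smooth part of $C_{b_\infty}$. We choose a smooth partition of unity in the variable $\theta$ such that each support is sent either into the core of one of the small annuli or into one half of the core of a neck.

On such a support, we express $P^X_k$ by means of (\ref{trans}) and of the formula (\ref{formula}) for that core. On a half of a neck, $s-s_0$ stays bounded, and $\be(s,T)$ is an entire function of $s-s_0$ and $\bt(T)$. For $s_0=0$, for instance, $s/T=s\cdot T^{-1}$ and $(T-s)^je^{s-T}=e^s\,\tau^{M-1}\cdot\tau(T-s)^j$. The value of this function at $\bt=0$ belongs to the closed set ${\mathcal E}$. It follows that, on the given support, the boundary data of the circle are given by an expression which is real-analytic jointly in $\theta$ and in $(\bd,p)$ near $(\bd_\infty,p_\infty)$. Summing with the partitions of unity, we obtain an identity
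\begin{equation}\label{fix}
\bd_k={\mathcal K}(\bd_k,p_k)\quad,
\end{equation}
where ${\mathcal K}$ is real-analytic near $(\bd_\infty,p_\infty)$ and does not depend on $k$. Moreover ${\mathcal K}$ is analytic with values in $C^4$ functions on the circles, whereas $\bd$ is measured in $C^3$. Hence $\p_{\bd}{\mathcal K}(\bd_\infty,p_\infty)$ is a compact operator.

\smallskip

{\it Step 3: the family.} The operator $1-\p_{\bd}{\mathcal K}(\bd_\infty,p_\infty)$ is Fredholm of index zero. It becomes invertible after adding an operator $\Pi$ of finite rank. The map
\[
(\bd,p)\longmapsto\big(\bd-{\mathcal K}(\bd,p)+\Pi\bd\,,\ p\big)
\]
then has an analytic inverse near $(\bd_\infty,p_\infty)$. So this point has a neighborhood ${\mathcal U}$ in which every solution of (\ref{fix}) satisfies
\[
\bd={\mathbf D}(\Pi\bd,p)\quad,
\]
where $(\Pi\bd,p)$ lies in a small compact box of a finite-dimensional space, and ${\mathbf D}$ is analytic near this box.

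We substitute ${\mathbf D}$ into the maps ${\mathbf Q}$ of the cylinders. We obtain real-analytic functions of finitely many variables, defined near the product of the box with ${\mathcal E}\times S^1$. This product is compact, so they are definable on a neighborhood of it. The functions $T=-\log|\phi(b)|$, $s$, $\theta$, $\be(s,T)$ and $e^{sJ_\alpha}$ are definable on the smooth fibres. This is where the exponential function is needed.

Let $Y$ be the set of points of the box whose component $b$ has a smooth fibre, multiplied by copies of $GL_N$ for the matrices $G^\alpha$ and $\tilde G^\alpha$. For $y\in Y$ and $q\in C_{b(y)}$, we define $f(y,q)$ by solving (\ref{formula}) and (\ref{QP}) for $P$, in the first core that contains $q$. This is a definable family. Its members need not be harmonic, or even continuous. But it contains $P_k$ whenever $(\bd_k,p_k)\in{\mathcal U}$.

\smallskip

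{\it Step 4: finitely many families suffice.} The choices made in Steps 1 and 2 can be restricted to countable lists that do not depend on the sequence. There are countably many families ${\mathcal C}$, and we fix on each a countable atlas of charts of the two types. We take rational shortening factors, centers and radii. We fix one map ${\mathbf Q}$ for each pair $(J,M)$, and one partition of unity for each finite covering of $S^1$ by rational arcs.

For each of these countably many choices, the limits $(\bd_\infty,p_\infty)$ that occur form a subset of a separable Banach space. By Lindel\"of's theorem, countably many of the neighborhoods ${\mathcal U}$ cover this subset. We thus get one sequence of definable families such that, for every sequence in $\WL$, one of these families contains infinitely many of the $P_k$. If no finite number of them contained all the conformal Gauss maps, we could choose each $P_k$ outside the first $k$ families. This is a contradiction.\hfill$\Box$

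\section{Proof of theorems}

\subsection{Proof of theorems~\ref{th-main} and~\ref{th-def}}

The round spheres form one deformation class and a semi-algebraic family. We set them aside. By analyticity, the non-umbilic points of any other $\vP\in\WL$ are dense in $\Sigma$.

Consider one of the families $f$ of proposition~\ref{pr-fam}. Let $Z$ be the set of triples $(y,q,x)$, with $x\in\R^m$, such that $f(y,\cdot)$ is differentiable at $q$ and
\[
f(y,q)\,\hat x=\hat x\quad,\qquad d_qf(y,q)\,\hat x=0\quad.
\]
We remove from $Z$ its fibres over those $(y,q)$ for which there are more than two solutions $x$. The remaining set is definable, and by (O2) it is a finite union of continuous graphs over cells.

Suppose that $f(y,\cdot)$ is the conformal Gauss map of $\vP\in\WL$. The fibre of a cell over $y$ is connected and $\vP$ is continuous. By lemma~\ref{lm-rec}, $\vP$ therefore coincides on this fibre with one of the graphs. By the same lemma, these fibres cover all the non-umbilic points. Hence the graph of $\vP$ is the closure of the fibre over $y$ of a union of some of our finitely many graphs. There are finitely many such unions. For each of them, we keep the definable set of those $y$ for which this closure is the graph of a conformal Willmore immersion of $C_{b(y)}$ of class $C^4$.

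We have obtained finitely many definable families $(\vP_y)_{y\in Y}$ whose members are all smooth Willmore immersions, and which together contain $\WL$. We split each $Y$ according to whether $\vP_y$ is injective or not, which is a definable condition. We then apply (O3) to $\vP_y$ and to its iterated tangential gradients along $C_{b(y)}$ up to order four, and we apply (O1) to the resulting pieces. We are left with finitely many path connected definable sets, on each of which $\vP_y$ and these derivatives are jointly continuous in $y$ and in the point.

Let $y(t)$ be a continuous path in one of these sets. The smooth fibres of ${\mathcal C}$ form a locally trivial smooth bundle, so there is a continuous path of diffeomorphisms from $\Sigma$ to $C_{b(y(t))}$. Composing with $\vP_{y(t)}$, we get a path of Willmore immersions of $\Sigma$. It is continuous in $C^4$, hence in $C^\infty$ by elliptic regularity in the charts $(z,b)$. Each of our sets thus lies in one deformation class, and if it contains an embedding, the deformations are through embeddings. As $W$ is constant on each class, theorem~\ref{th-main} follows.

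We discard the sets on which $W>\Lambda$, we take the disjoint union of the others, and we project the graphs of the $\vP_y$ to $\R^m$. This proves theorem~\ref{th-def}.\hfill$\Box$

\subsection{Proof of theorem~\ref{th-app}}

A convergent sequence in a finite set is eventually constant, which gives (i). By theorem~\ref{th-main}, there is $\delta>0$ such that every Willmore immersion of $\Sigma$ with $W<\min\{8\pi,\omega^m_g\}$ satisfies $W<\min\{8\pi,\omega^m_g\}-\delta$. The compactness theorem of \cite{BR} then applies. For $m=3$, Marques and Neves \cite{MN} proved that $\beta_g^3\ge2\pi^2$ for all $g\ge1$, whence $\omega_g^3\ge4\pi^2-4\pi>8\pi$. This proves (ii).

A path of embeddings stays in one isotopy class, so (iii) is contained in theorem~\ref{th-main}. The intersections considered in (iv) form a definable family by theorem~\ref{th-def}, and (O1) bounds the number of their components.

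Finally, $\beta_g^m$ is less than $8\pi$ and is attained by a Willmore embedding \cite{Si}, \cite{BK}, and $\beta_g^m\to8\pi$ as $g\to\infty$ \cite{KLS}. So there are infinitely many energies below $8\pi$. For $\Lambda<8\pi$, only finitely many genera have $\beta^m_g\le\Lambda$, and each of them contributes finitely many energies up to $\Lambda$. This proves (v).\hfill$\Box$

\end{document}
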